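\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\Qb{\overline{\mathbb Q}}
\def\A{\mathcal A}\def\T{\mathcal T}\def\M{\mathcal M}\def\O{\mathcal O}
\def\ord{{\rm ord}}\def\End{{\rm End}}\def\Gal{{\rm Gal}}\def\sep{{\rm sep}}

\begin{document}

\begin{center}
{\LARGE\bf Automorphic forms for Fuchsian groups:\\ Integrality and arithmeticity modulo one prime}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $J$ be a modular function with algebraic $q$-expansion for any Fuchsian group of finite covolume with a cusp. When the group is non-arithmetic and $p$ is a large prime not appearing in the denominators of $J$, we determine which families of series $J(\lambda q^n)$, $p\nmid n$, are algebraically independent modulo $p$. It follows that the group is arithmetic if and only if, for a single large prime $p$, the function $J$ is $p$-integral and satisfies one modular equation modulo $p$. We assume neither a geometric origin nor a Frobenius structure.
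\end{abstract}

\section{Introduction}

The $j$-function has integer coefficients and satisfies modular equations, and both facts are explained by elliptic curves. A general Fuchsian group comes with no family of varieties. For triangle groups one can use the hypergeometric equation instead, see \cite{DGMS}. In this way Movasati and Shokri \cite{MS} found the primes in the denominators of the Hauptmodul, and saw that there are finitely many exactly for the arithmetic groups. They asked for an intrinsic link between integrality and arithmeticity, and pointed to the absence of a Hecke theory in the non-arithmetic case. In this article we relate these three notions for all Fuchsian groups with a cusp.

Let $\Gamma\subset{\rm PSL}(2,\R)$ be a Fuchsian group of finite covolume with a cusp of width $h$ at $\infty$, and put $q=\kappa\exp(2\pi i\tau/h)$. We say that $\Gamma$ is \emph{defined over $\Qb$} if, for some $\kappa\in\C^*$, its field of modular functions is generated over $\C$ by functions with algebraic $q$-expansions. We assume this throughout, in order to speak about denominators, and we fix one such function
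$$
J=q^{-1}+c_0+c_1q+\cdots,\qquad c_i\in\Qb .
$$
For a triangle group we take the Hauptmodul of \cite{MS}, divided by its leading coefficient. For each prime $p$ we fix an embedding $\Qb\subset\Qb_p$ and put $k=\overline{\mathbb F}_p$. We call $J$ \emph{$p$-integral} if all the $c_i$ are $p$-adic integers, and then $\bar J\in k((q))$ denotes its reduction.

By a theorem of Margulis \cite{Ma}, $\Gamma$ is non-arithmetic if and only if its commensurator is discrete. In this case the stabilizer of $\infty$ in the commensurator is generated by $\tau\mapsto\tau+h/N$ for an integer $N\geq1$.

\begin{theo}\label{main}
Let $\Gamma$ be non-arithmetic. For all but finitely many primes $p$ the following holds. If $J$ is $p$-integral, then the series
$$
\bar J(\lambda_1q^{n_1}),\ \ldots,\ \bar J(\lambda_rq^{n_r}),\qquad \lambda_i\in k^*,\quad n_i\geq1,\quad p\nmid n_i,
$$
are algebraically independent over $k(q)$ if and only if the pairs $(n_i,\lambda_i^N)$ are distinct. For the triangle group of type $(m_1,m_2,\infty)$ this holds for every $p>2m_1m_2$, and for the type $(m,\infty,\infty)$ for every $p>2m$.
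\end{theo}

The excluded primes do not depend on $r$, $n_i$, $\lambda_i$ or the degree of a possible relation. This is the main point, since independence in characteristic zero only excludes relations of a given degree, for primes which are large in terms of that degree.

\begin{coro}\label{criterion}
For each sufficiently large prime $p$, the group $\Gamma$ is arithmetic if and only if $J$ is $p$-integral and
$$
P\bigl(\bar J(q),\bar J(\lambda q^n)\bigr)=0
$$
for some non-zero $P\in k[x,y]$, some $\lambda\in k^*$ and some $n>1$ prime to $p$.
\end{coro}

Thus every large prime detects non-arithmeticity. Either it appears in a denominator, or there is no modular equation modulo it. In the second case there are also no Hecke operators and no congruences of Ramanujan type away from $p$.

\begin{coro}\label{nohecke}
Let $\Gamma$ and $p$ be as in Theorem \ref{main}, with $J$ $p$-integral. Let $f=\sum a_nq^n$ be a meromorphic modular form of even weight for $\Gamma$, with $p$-integral algebraic coefficients and non-constant reduction.
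\begin{enumerate}
\item For a prime $\ell\neq p$ and $c\in k^*$, the series $\sum(\bar a_{\ell n}+c\,\bar a_{n/\ell})q^n$ is not the reduction of a modular form for $\Gamma$ of any even weight. In particular $f$ is not an eigenform of $T_\ell$ modulo $p$.
\item Every arithmetic progression with modulus prime to $pN$ contains infinitely many $n$ with $\bar a_n\neq0$.
\end{enumerate}
\end{coro}

\begin{coro}\label{heckegroup}
Let $\Gamma$ be the Hecke group of type $(2,m,\infty)$, $m\neq3,4,6$, and let $p>4m$ with $p\equiv\pm1\pmod m$. Then all the series $\bar J(\lambda q^n)$, with $\lambda\in k^*$ and $p\nmid n$, are algebraically independent over $k(q)$.
\end{coro}

We do not prove that integrality at almost all primes by itself implies arithmeticity. Corollary \ref{criterion} reduces that statement to finding one congruence at one prime.

For subgroups of finite index in ${\rm SL}(2,\Z)$, Calegari, Dimitrov and Tang \cite{CDT} proved that bounded denominators characterize congruence forms. For non-arithmetic groups, integrality and reduction modulo $p$ have been studied when a modular embedding is given \cite{BM,MZ,BL}. The analogue of Theorem \ref{main} in characteristic zero belongs to the Ax--Lindemann theorem of Casale, Freitag and Nagloo \cite{CFN}. In characteristic $p$, Voloch \cite{Vo} proved the transcendence of $j(q)$ over $k(q)$. The result closest to Corollary \ref{criterion} is the criterion of Krishnamoorthy \cite{Kr} for a projective curve over a finite field to be a Shimura curve. It assumes an \'etale correspondence and a compatible versal $p$-divisible group, and uses the canonical liftings of Mochizuki \cite{Mo} and Xia. We use the same lifting argument. Our task is to produce the $p$-divisible group, the compatibility and the \'etaleness from the $q$-expansion alone.

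Dwork's method derives integrality from a Frobenius structure, see \cite{MS,BV,VM}. In \S\ref{ante} we go in the opposite direction and construct a $p$-divisible group from integrality. In \S\ref{rel} we use it to lift algebraic relations to characteristic zero. Theorem \ref{main} and its corollaries are proved in \S\ref{proofs}.

\section{Frobenius antecedents}\label{ante}

\subsection{Good primes}\label{good}

Choose a torsion-free subgroup of finite index in $\Gamma$ with an even number of cusps. Any subgroup of index two in a torsion-free one will do. Let $X$ be its compactified quotient, $D$ the divisor of cusps, $\Omega=\Omega^1_X(D)$, and $\chi=\deg\Omega$. The number $\chi$ is positive and even. Let $eh$ be the width of the cusp $\infty$ of $X$. Until the end of \S\ref{triangle} we write $q$ for $q^{1/e}$. For $p\nmid e$ this affects neither integrality nor algebraic independence, and it replaces $N$ by $eN$.

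Choose a line bundle $L$ with $L^2\cong\Omega$. The Schwarzian equation of $\tau$ defines a bundle $V\supset L$ of rank two with a connection $\nabla:V\to V\otimes\Omega$, see \cite[Ch.~I]{Mo}. Its residues are nilpotent, its determinant is trivial, and the Kodaira--Spencer map $L\to(V/L)\otimes\Omega$ is an isomorphism. These data are defined over $\Qb$. Formally at $\infty$ there is a basis $e_0,e_1$ with $e_1\in L$ and
\begin{equation}\label{basis}
\nabla e_0=0,\qquad \nabla e_1=e_0\,\frac{dq}{q},\qquad \det(e_0,e_1)=1 .
\end{equation}

Let $W$ be the ring of Witt vectors of $k$. We call $p$ \emph{good} if $p\nmid e$, $p\geq\chi+2$, and $(X,D,V,L,\nabla)$ has a smooth model over $W$ with the properties above, on which $J^{-1/e}$ is a formal parameter along $\infty$. All but finitely many primes are good, and a good prime is at least $5$.

For the triangle group $(m_1,m_2,\infty)$ take a subgroup of index two in the kernel of the map onto $\Z/m_1\times\Z/m_2$. Then $\chi=2(m_1m_2-m_1-m_2)$. For $p>2m_1m_2$ the Galois closure of $X$ over the $J$-line has degree prime to $p$, so it has good reduction \cite{SGA}. The Gauss equation has coefficients in $\Z[1/(2m_1m_2)]$. Hence such $p$ are good. For $(m,\infty,\infty)$ the same construction with $\Z/m$ gives $\chi=2m-2$, and every $p>2m$ is good.

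\emph{In the rest of \S\ref{ante} and in \S\ref{rel}, $p$ is good and $J$ is $p$-integral.} Then $q$ is a formal parameter over $W$, and $e_0,e_1$ is a basis of $V$ over $W[[q]]$. We denote the special fibre by $X_k$ and its function field by $K\subset k((q))$. This extension is separable, so
\begin{equation}\label{sep}
K\cap k((q))^p=K^p .
\end{equation}

\subsection{Lattices}

Let $\A$ be the $p$-adic completion of $W((q))$, and let $\T=\A e_0\oplus\A e_1$ with the connection \eqref{basis}. For a lift $\varphi$ of the absolute Frobenius to $\A$, define a $\varphi$-linear map $\Phi:\T\to\T$ by
\begin{equation}\label{tate}
\Phi e_0=e_0,\qquad \Phi e_1=pe_1+\log\bigl(\varphi(q)/q^p\bigr)e_0 .
\end{equation}
It is horizontal, and the maps for different $\varphi$ are related by Taylor's formula. This is the Dieudonn\'e module of the Tate curve over $k((q))$, compare \cite{Ka2}.

We cover the $p$-adic completion of $X$ by small affine open sets with ring $R$ and an \'etale coordinate $s$. We take $s$ to be an equation of $D$ if the open set meets $D$, and a unit otherwise. Expansion at $\infty$ gives $R\subset\A$. The Frobenius lift with $\varphi(s)=s^p$ extends to $\A$, and
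$$
R=\bigoplus_{i=0}^{p-1}s^i\varphi(R),\qquad \A=\bigoplus_{i=0}^{p-1}s^i\varphi(\A).
$$

By a \emph{lattice} we mean a subsheaf $M$ of the constant sheaf $\T$ on this formal curve such that:
\begin{itemize}
\item locally $M=Ra\oplus Rb$ with $\det(a,b)=1$;
\item $\nabla M\subset M\otimes\Omega$, and the residues are nilpotent;
\item $L_M:=(M/p)\cap k((q))e_1$ is non-zero, hence a line subbundle of $M/p$.
\end{itemize}
The first condition gives $M=\T\cap M[1/p]$. The bundle $V$ is a lattice. For a lattice $M$, choose the basis so that $b$ lifts a generator of $L_M$, and put
$$
M^\sharp=RA\oplus RB\subset\T,\qquad A=\Phi a,\quad B=p^{-1}\Phi b .
$$
We have $\det(A,B)=1$. The module $M^\sharp$ does not depend on the basis. By Taylor's formula, a change of $\varphi$ changes $\Phi a$ and $\Phi b$ by elements of $pR\,\Phi(M)$, so $M^\sharp$ does not depend on $\varphi$ either. It is the renormalized Frobenius pull-back of \cite{Mo}; see also \cite{LSYZ}. The next lemma is an integral form of the Frobenius antecedent of Christol and Dwork \cite{CD}.

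\begin{lemm}\label{antecedent}
For every lattice $M$ there is a unique lattice $M_1$ with $M_1^\sharp=M$.
\end{lemm}

\begin{proof}
The $p$-curvature of $\T/p$ has kernel $k((q))e_0$. Hence $U=(M/p)\cap k((q))e_0$ is a line subbundle of $M/p$. Its inverse image in $M$ is $M^-=M\cap\T^-$, where
$$
\T^-=\A e_0\oplus p\A e_1=\bigoplus_{i=0}^{p-1}s^i\Phi(\T).
$$
Put $\theta=\nabla_{s\,d/ds}$. Since $\theta(s^i\Phi v)=s^i\Phi((i+p\theta)v)$, the projection to the $i$-th summand is
$$
\Pi_i=\lim_{l\to\infty}\bigl(1-(\theta-i)^{p-1}\bigr)^{p^l}.
$$
Therefore $\Pi_i$ preserves $M^-$. We claim that $\Pi_iM^-=s^i\Pi_0M^-$. This is clear if $s$ is a unit. Otherwise $\theta$ is nilpotent on $M^-/sM^-$, so for $0<i<p$ we have $\Pi_iM^-\subset sM^-$, and hence $\Pi_iM^-=s\Pi_{i-1}M^-$.

Put $M_1=\{v\in\T:\Phi v\in M\}$. Then $\Phi(M_1)=\Pi_0M^-$, and the claim says that $\Phi$ induces an isomorphism
\begin{equation}\label{descent}
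\varphi^*M_1\cong M^- .
\end{equation}
By faithful flatness $M_1$ is locally free of rank two. Let $a,b$ be a local basis. Then $\varphi(\det(a,b))\in R^*$, so we may assume $\det(a,b)=1$. The relation $\Phi\theta=p^{-1}\theta\Phi$ shows that $M_1$ is stable under $\theta$, with nilpotent residues. Let $\alpha,\beta\in k((q))$ be the $e_0$-coordinates of $a,b$ modulo $p$. The vectors $\alpha^pe_0$ and $\beta^pe_0$ lie in $U$. By \eqref{sep} the ratio $(\alpha:\beta)$ is defined over $K$, so $L_{M_1}\neq0$.

We have $M_1^\sharp\subset\T\cap M[1/p]=M$, and comparing determinants gives equality. Conversely, if $M'^\sharp=M$, then $M^-=R\,\Phi(M')$ and so $\Phi(M')=\Pi_0M^-$. This proves uniqueness, and the local modules $M_1$ glue.
\end{proof}

A horizontal map commutes with $\Pi_0$. Hence the functor $\varphi^*$ on logarithmic connections is fully faithful, a fact which we use in \S\ref{triangle}. Starting from $V_0=V$, Lemma \ref{antecedent} gives lattices $V_j$ with
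$$
V_{j+1}^\sharp=V_j,\qquad j\geq0 .
$$
We will show that they converge in $\T$.

\subsection{The Hasse invariant}

The differential in the next lemma is the square Hasse invariant of \cite{Mo,BW}.

\begin{lemm}\label{hasse}
Modulo $p$, $(dq/q)^{p-1}$ is a regular section of $\Omega^{p-1}$. Its zeros are double and lie outside $D$. The $p$-curvature of $V$ vanishes nowhere, and the Kodaira--Spencer map of each $L_{V_j}$ is an isomorphism. If $(dq/q)^{(p-1)/2}$ is also rational on $X_k$, then $V_j/p=V/p$ inside $\T/p$ for all $j$.
\end{lemm}

\begin{proof}
We work modulo $p$. Fix $x\in X_k$, with local ring $\O_x$ and local parameter $s$. Put $\delta=s\,d/ds$ if $x\in D$, and $\delta=d/ds$ otherwise. Let $w=\delta q/q$. The $p$-curvature $\Psi=\nabla_\delta^p-\nabla_{\delta^p}$ satisfies $\Psi e_0=0$ and $\Psi e_1=-w^pe_0$. If $b_j=y_je_1$ generates $L_{V_j}$ at $x$, then
\begin{equation}\label{dets}
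\det(\nabla_\delta b_j,b_j)=wy_j^2,\qquad \det(\Psi b_j,b_j)=-w^py_j^2
\end{equation}
belong to $\O_x$. Thus $w^{p-1}\in K$. Put $\nu=\ord_xw^{p-1}$ and $d_j=\ord_x(wy_j^2)$. Since $d_0=0$, we have $\nu\geq0$. This holds at all points, so also $\nu\leq(p-1)\chi$.

Write $b_j=z'A+zB$ in the basis $A,B$ of $V_{j+1}^\sharp$, and put $\epsilon_j=\ord_xz$. We have $A=y_{j+1}^{-p}e_0$ and $B\equiv y_{j+1}^pe_1$ modulo $e_0$. Hence $z=y_j/y_{j+1}^p$, and
\begin{equation}\label{orders}
\nu=pd_{j+1}-d_j+2\epsilon_j .
\end{equation}

If $x\in D$, the value of $\Psi$ at $x$ is minus the residue of $\nabla$, so \eqref{dets} gives $\nu=0$. Let $x\notin D$. If $\epsilon_j>0$ we can take $z'=1$. As the line spanned by $A$ is stable under $\nabla$, we get $wy_j^2\equiv-\delta z\pmod z$. Therefore $\epsilon_0\leq1$, and $d_j=\epsilon_j-1$ whenever $p\nmid\epsilon_j$. Whether or not $p$ divides $\epsilon_j$, equation \eqref{orders} now gives
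$$
d_j+1\equiv\pm(\nu-1)\pmod p .
$$
Comparing $j=0$ and $j=1$, we find $d_1\equiv0$ or $-2$ modulo $p$. But $pd_1\leq\nu\leq(p-1)\chi$, so $d_1\leq\chi-1\leq p-3$. Hence $d_1=0$ and $\nu=2\epsilon_0\in\{0,2\}$.

At every point, \eqref{orders} and induction now give $d_j=0$ and $2\epsilon_j=\nu$ for all $j$. In $V/p$ we have $\Psi B=-(wy_1^2)^pA$, so $\Psi$ does not vanish at $x$.

Finally, suppose that $w^{(p-1)/2}\in K$. Then $y_{j+1}^{p-1}\in K$, and so $y_j/y_{j+1}=zy_{j+1}^{p-1}\in K$. Its square is a unit at $x$. Thus $L_{V_j}=L_{V_{j+1}}$. Since $V_j/p$ is generated by $b_j$ and $\nabla_\delta b_j$, the last assertion follows.
\end{proof}

By the lemma, $K(w^{(p-1)/2})\subset k((q))$ is an unramified extension of $K$ of degree at most two. We replace $X$ by the corresponding \'etale cover over $W$ and pull back the $V_j$. The inequality $p\geq\chi+2$ will not be used again.

\subsection{A converse to Dwork's theorem}

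We write $M\equiv M'\pmod{p^n}$ if $M$ and $M'$ have the same image in $\T/p^n$.

\begin{lemm}\label{contract}
Let $M,M'$ be lattices congruent to $V$ modulo $p$, and let $n\geq1$. If $M\equiv M'$ and $M^\sharp\equiv M'^\sharp$ modulo $p^n$, then $M\equiv M'$ modulo $p^{n+1}$.
\end{lemm}

\begin{proof}
We work at a point $x$, with the notation of the last proof. Let $a,b$ be a basis of $M$ of determinant one, with $b$ lifting a generator of $L_M$. Then $M'$ has a basis $a'=(1+p^ng)a$, $b'=(1+p^ng)b$ of determinant one, with $g\in\End(\T)$. The reduction $\bar g$ has trace zero. We must show that $\bar g$ is regular, that is, $\bar g\in\End(M/p)_x$. By changing $a',b'$ we may add to $\bar g$ any regular endomorphism of trace zero.

Both lattices are stable under $\nabla$, so $[\nabla_\delta,\bar g]$ is regular. Since ${\rm ad}(\nabla_\delta^p)=({\rm ad}\nabla_\delta)^p$, the commutator $[\Psi,\bar g]$ is regular too. In a suitable basis of $M/p$ we have $\Psi=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, and this forces all entries of $\bar g$ except the upper right one to be regular. So we may assume $\bar g=f\Psi$ with $f\in k((q))$. As $\Psi$ commutes with $\nabla_\delta$, we have $\delta f\in\O_x$. Write $f=\sum_{i<p}s^if_i^p$. Then $f_i\in\O_x$ for $i>0$, so we may assume that $f$ is a $p$-th power.

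Put $\gamma=\det(gb,b)$, the $a$-coordinate of $gb$. Then
$$
p^{-1}\Phi b'\equiv B+p^{n-1}\varphi(\gamma)A\pmod{p^n}.
$$
The second hypothesis gives $\bar\gamma^p\in\O_x$, and so $\bar\gamma\in\O_x$ by \eqref{sep}. But $\bar\gamma=f\det(\Psi b,b)$, and the last factor has order $\nu\leq2$. Hence $f\in K$ and $\ord_xf\geq-2$. By \eqref{sep}, $f$ is a $p$-th power in $K$, and therefore $f\in\O_x$.
\end{proof}

Lemmas \ref{hasse} and \ref{contract} show, by induction on $n$, that $V_j\equiv V_{j+1}\pmod{p^n}$ for all $j\geq n-1$. Hence there is a lattice $\M$ with
\begin{equation}\label{limit}
\M\equiv V_j\pmod{p^{j+1}}\qquad\text{for all }j .
\end{equation}
The operation $\sharp$ loses at most one power of $p$ in a congruence, so $\M^\sharp=\M$. Thus $(\M,\nabla,\Phi)$ is a logarithmic $F$-crystal on $X_k$ with $\M/p=V/p$.

\begin{theo}\label{pdiv}
Outside $D$, $\M$ is the Dieudonn\'e crystal of a $p$-divisible group $G$ of height two and dimension one, with the following properties.
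\begin{enumerate}
\item At each point $G$ is the universal deformation of its fibre in characteristic $p$. Some fibres are supersingular.
\item Over $k((q))$, $G$ is the $p$-divisible group of the Tate curve with parameter $q$.
\item At each cusp $x$ there is a formal parameter $q_x$ such that $\M$ has a basis over $W[[q_x]]$ on which $\nabla$ and $\Phi$ are given by \eqref{basis} and \eqref{tate}, with $q_x$ in place of $q$.
\end{enumerate}
\end{theo}

\begin{proof}
Over a smooth $k$-variety, and over $k((q))$, the Dieudonn\'e functor identifies $p$-divisible groups with locally free $F$-crystals in which the span of the image of Frobenius contains all multiples of $p$ \cite{dJ1}. This gives $G$. Assertion 2 holds because $\M\otimes\A=\T$. Universality follows from the Kodaira--Spencer isomorphism. The fibre at $x$ is supersingular when $\Phi$ is nilpotent on it, that is, when $L$ and $A$ span the same line at $x$. These points are the zeros of $(dq/q)^{p-1}$, which exist since $\chi>0$.

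Assertion 3 is Dwork's usual argument. Let $s$ be a parameter at the cusp and $\varphi(s)=s^p$. As $\nu=0$ there, $\Phi$ is not nilpotent on the fibre. Successive approximation gives a basis vector $e'_0$ over $W[[s]]$ with $\Phi e'_0=e'_0$. It is horizontal because $\theta\Phi=p\Phi\theta$. Choose $e_1'$ lifting a generator of $L_\M$, with $\det(e'_0,e'_1)=1$. Then
$$
\nabla e'_1=\omega e'_0,\qquad\Phi e'_1=p(e'_1+fe'_0),\qquad\varphi^*\omega=p\omega+p\,df,
$$
with $f\in W[[s]]$. The residue of $\omega$ is a unit fixed by Frobenius. After multiplying $e_0'$ by an element of $\Z_p^*$, it is $1$. Then $\omega=dq_x/q_x$ for a series $q_x=cs+\cdots$ over $W[1/p]$. We can choose $c\in1+pW$ so that $\varphi(q_x)/q_x^p=\exp(pf)$. The Dieudonn\'e--Dwork lemma \cite{DGS} says that $u\in1+sW[1/p][[s]]$ is integral if $\varphi(u)/u^p\in1+psW[[s]]$. Hence $q_x\in W[[s]]$.
\end{proof}

\section{Relations modulo $p$}\label{rel}

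\subsection{The Kummer class}\label{kummer}

For a field $E$ of characteristic $p$ put $\widehat E=\varprojlim E^*/E^{*p^l}$, written additively. This is a torsion-free, $p$-adically separated $\Z_p$-module. It classifies extensions of $\Q_p/\Z_p$ by $\mu_{p^\infty}$ over $E$, and such extensions have no automorphisms. For $E\subset k((q))$, let $E^s$ be the separable closure of $E$ inside $k((q))$.

Over $K$ the group $G$ is ordinary. Let $\eta:\Gal(K^\sep/K)\to\Z_p^*$ be the character of its \'etale quotient. Since $\Phi$ acts on the generator of $\det\M$ by $p$, the multiplicative part is $\mu_{p^\infty}\otimes\eta^{-1}$. By Theorem \ref{pdiv}, $\eta$ is trivial over $K^s$, and the extension class $u\in\widehat{K^s}$ maps to the class of $q$ in $\widehat{k((q))}$. In $\widehat{K^\sep}$ we have
\begin{equation}\label{galois}
\sigma u=\eta(\sigma)^2u .
\end{equation}

There are three kinds of points on $X_k$. At an ordinary point, $\eta$ is unramified and $u$ has valuation zero. At a cusp $x$, $\eta$ is unramified and $u$ is a $\Z_p^*$-multiple of the class of $q_x$. At a supersingular point, the inertia group has infinite image under $\eta$, by Igusa's theorem on the universal deformation \cite[Theorem 4.3]{Ka1}. In particular $\eta$ has infinite order.

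Fix $\lambda_i,n_i$ as in Theorem \ref{main}. Let $K_i\subset k((q))$ be the image of $K$ under $q\mapsto\lambda_iq^{n_i}$. It is algebraic over $k(\bar J(\lambda_iq^{n_i}))$. Let $G_i,\eta_i,u_i$ be the objects over $K_i$ corresponding to $G,\eta,u$.

\subsection{Reduction to two series}

The following proof combines the argument of Ax \cite{Ax} with Voloch's use of Igusa's theorem \cite{Vo}.

\begin{prop}\label{pairs}
If $K_1,\ldots,K_r$ are pairwise algebraically independent over $k$, then they are algebraically independent over $k(q)$.
\end{prop}

\begin{proof}
Put $K_0=k(q)$ and $\eta_0=1$, and let $u_0$ be the class of $q$. Let $F=K_0K_1\cdots K_r$. We must show that ${\rm trdeg}_kF\geq r+1$.

First, $u_0,\ldots,u_r$ are $\Z_p$-linearly independent in $\widehat{F^\sep}$. Each is non-zero, so a shortest relation would have at least two terms. By \eqref{galois} we would get $\eta_i^2=\eta_j^2$ on $\Gal(F^\sep/F)$ for some $i<j$. This group has open image in the absolute Galois group of $K_j$. If $i>0$, it has open image in the product of those of $K_i$ and $K_j$. In both cases $\eta$ would have finite order, a contradiction.

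Next, define $\Theta:k((q))\to k((q))[[\xi]]$ by $q\mapsto q(1+\xi)$. If $v$ is $q^a$ times a $p^l$-th power in $k((q))$, then
\begin{equation}\label{flow}
\Theta v\equiv(1+\xi)^av\pmod{\xi^{p^l}} .
\end{equation}
For every $l\geq1$ the class $u_i$ provides such a $v\in K_i^s$ with $p\nmid a$, and $K_i^s$ is separable algebraic over $k(v)$. By Hensel's lemma $\Theta(K_i^s)\subset K_i^s[[\xi]]$, and then $\Theta(F^s)\subset F^s[[\xi]]$. So $\Theta$ induces a map $\Omega^1_{F^s/k}\to\Omega^1_{F^s/k}[[\xi]]$, with $d\xi=0$.

Let $\Lambda$ be the saturation of $\sum\Z_pu_i$ in $\widehat{F^s}$. It has no divisible element other than $0$, so it is free of rank $r+1$. Logarithmic differentiation embeds $\Lambda/p$ in $\Omega^1_{F^s/k}$. Let $\omega_0,\ldots,\omega_r$ be the images of a basis. Every element of $\Lambda$ maps into the saturated submodule $q^{\Z_p}$ of $\widehat{k((q))}$. Hence \eqref{flow}, applied for all $l$, gives $\Theta\omega_i=\omega_i$.

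Suppose that $\sum c_i\omega_i=0$ is a shortest relation over $F^s$, with one coefficient equal to $1$. Then $\Theta c_i=c_i$, and so $c_i\in k$. The Cartier operator gives $\sum c_i^{1/p}\omega_i=0$, and so $c_i\in\mathbb F_p$. This contradicts the choice of the $\omega_i$. Thus ${\rm trdeg}_kF=\dim\Omega^1_{F^s/k}\geq r+1$.
\end{proof}

\subsection{Lifting a relation}

We recall the canonical lifting of \cite{Mo}.

\begin{lemm}\label{canonical}
Let $(Y,E)$ be a smooth projective pointed curve over $k$ with $\deg\Omega_Y^1(E)>0$. Suppose given a logarithmic crystal of rank two on it, and a line subbundle of its value on $Y$ whose Kodaira--Spencer map is an isomorphism. Over each $W/p^l$, and over $W$, there is a lift of $(Y,E)$ on which the line subbundle lifts. It is unique up to unique isomorphism.
\end{lemm}

\begin{proof}
Let $T$ be the dual of $\Omega^1_Y(E)$. The lifts of the curve from $W/p^l$ to $W/p^{l+1}$ form a torsor under $H^1(Y,T)$. Through the Kodaira--Spencer isomorphism, the obstruction to lifting the subbundle lies in the same group, and changing the curve by a class changes the obstruction by that class, up to sign. So exactly one lift is unobstructed. As $H^0(Y,T)=0$, it has no automorphisms and the lifted subbundle is unique. The limit is algebraic by Grothendieck's existence theorem.
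\end{proof}

Let $(\tilde X,\tilde D)$ be the lift of $(X_k,D)$ attached to $\M$. We do not claim that it equals $X$. Identify an algebraic closure of $W[1/p]$ with $\C$, compatibly with $\Qb$. Let $\tilde\Gamma$ be a Fuchsian group uniformizing $\tilde X\setminus\tilde D$, normalized so that the cusp $\infty$ of $\tilde X$ is at $\infty$, and let $\tilde h$ be its width.

\begin{prop}\label{lift}
Suppose that $K_1$ and $K_2$ are algebraically dependent over $k$. Then the commensurator of $\tilde\Gamma$ contains a map $\tau\mapsto\frac{n_2}{n_1}\tau+c$, and the reduction of its correspondence on $\tilde X$ contains the curve with function field $K_1K_2$. If $n_1=n_2$, then $\exp(2\pi ic/\tilde h)$ is a unit of $W$ which reduces to $\lambda_2/\lambda_1$.
\end{prop}

\begin{proof}
We may assume $\gcd(n_1,n_2)=1$. The field $F=K_1K_2$ has transcendence degree one. Since $p\nmid n_i$, the extensions $K_i\subset F\subset k((q))$ are separable. Hence $\widehat{F^s}$ embeds in $\widehat{k((q))}$, and
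$$
n_1u_2=n_2u_1 .
$$
By \eqref{galois}, $\eta_1^2=\eta_2^2$ over $F$. Replace $F$ by the extension of degree at most two inside $F^s$ defined by $\eta_1/\eta_2$. Over $F^\sep$ there is a unique isomorphism $G_1\cong G_2$ which is $1$ on the \'etale quotients and $n_2/n_1$ on the multiplicative parts. By uniqueness it descends to $F$.

Let $Z$ be the smooth projective curve with function field $F$, and let $\pi_1,\pi_2:Z\to X_k$ be the two maps. The three kinds of points in \S\ref{kummer} remain distinguishable after finite extensions. So $\pi_1^{-1}(D)$ and $\pi_2^{-1}(D)$ are the same set $E$.

We claim that the $\pi_i$ are \'etale outside $E$. A homomorphism between the generic fibres of $p$-divisible groups over a discrete valuation ring of characteristic $p$ extends to the ring \cite{dJ2}. Hence $\pi_1^*G\cong\pi_2^*G$ on $Z\setminus E$. Let $z\notin E$. The completed local rings at $\pi_1(z)$ and $\pi_2(z)$ are universal deformation rings of the same group, and their maps to $\widehat\O_z$ classify the same deformation. So they have the same image $R_0$, and $G_1\cong G_2$ over $R_0$. The fraction field of $R_0$ contains $K_1K_2$, and $\eta_1=\eta_2$ over it. Thus it contains $F$, and $R_0=\widehat\O_z$.

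We claim next that the $\pi_i$ are tame at $z\in E$. Let $q_1,q_2$ be the images, in the completion $F_z$, of the parameters of Theorem \ref{pdiv} at the two cusps. Their classes in $\widehat{F_z}$ differ by a factor in $\Z_p^*$. Taking valuations, this factor is a fraction $b/a$ with $a,b$ coprime and prime to $p$. Then $q_2^a/q_1^b\in k^*$. So, up to constants, $q_1=\varpi^a$ and $q_2=\varpi^b$ for some $\varpi\in F_z$. As before $k((\varpi))$ contains $F$, so it equals $F_z$.

Over $W[[\varpi]]$, both $\pi_1^*\M$ and $\pi_2^*\M$ have constant nilpotent connection matrices with respect to $d\varpi/\varpi$. A horizontal map between them over the completion of $W((\varpi))$ therefore has a constant matrix. Hence the isomorphism $\pi_1^*\M\cong\pi_2^*\M$ extends across $E$. It respects the line subbundles, which are the Hodge filtrations.

Each tame cover $\pi_i$ lifts uniquely to a cover $\tilde Z_i\to\tilde X$ which is \'etale outside $\tilde D$ \cite{SGA}. The line subbundle lifts to $\tilde Z_i$ by pull-back, and its Kodaira--Spencer map is an isomorphism. By Lemma \ref{canonical}, $\tilde Z_1\cong\tilde Z_2$. We obtain a finite \'etale correspondence on $\tilde X\setminus\tilde D$ which lifts $Z$.

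The place $q=0$ of $F$ lies over $(\infty,\infty)$, with ramification indices $n_1$ and $n_2$. Over $\C$, the corresponding branch is thus given by an element $\tau\mapsto\frac{n_2}{n_1}\tau+c$ of the commensurator. If $n_1=n_2=1$, the branch is an automorphism of the formal disc at $\infty$ over $W$. Its derivative is $\exp(2\pi ic/\tilde h)$, and its reduction is $q\mapsto(\lambda_2/\lambda_1)q$.
\end{proof}

\section{Proofs}\label{proofs}

\subsection{Proof of Theorem \ref{main}}

Recall that $N$ has been replaced by $eN$. For a root of unity $\zeta$, the functions $J(q)$ and $J(\zeta q)$ are algebraically dependent in characteristic zero if and only if $\zeta^{eN}=1$. Indeed, dependence means that $J(\zeta q)$ is invariant under a subgroup of finite index in $\Gamma$, that is, the corresponding translation lies in the commensurator. Such a relation can be scaled to have non-zero reduction. This proves the `only if' part.

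By Proposition \ref{pairs}, it remains to show that if $K_1$ and $K_2$ are algebraically dependent, then
\begin{equation}\label{goal}
n_1=n_2,\qquad(\lambda_2/\lambda_1)^{eN}=1 .
\end{equation}

As $p$ varies, the \'etale cover taken after Lemma \ref{hasse} leaves finitely many possibilities for $(X,D)$, all non-arithmetic. There are finitely many arithmetic curves with a given genus and number of cusps \cite{Ta}, and they are defined over $\Qb$. Non-isomorphic hyperbolic curves have non-isomorphic reductions at almost all primes. Since $\tilde X$ and $X$ have the same reduction, $\tilde\Gamma$ is non-arithmetic for all but finitely many $p$.

Its commensurator is then discrete. A Fuchsian group with a cusp has covolume at least $\pi/3$, so the commensurator contains $\tilde\Gamma$ with index at most $6\chi$. In a discrete group, the stabilizer of a cusp contains no hyperbolic element. Proposition \ref{lift} therefore gives $n_1=n_2$. It also shows that $\lambda=\lambda_2/\lambda_1$ is the reduction of a root of unity $\zeta$ of order at most $6\chi$, and that $[K_1K_2:K_i]\leq6\chi$. Hence $\bar J(q)$ and $\bar J(\lambda q)$ satisfy a polynomial relation whose degree is bounded by a constant $C$ independent of $p$.

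If $\zeta^{eN}\neq1$, the series $J(q)^aJ(\zeta q)^b$, $0\leq a,b\leq C$, are linearly independent. Some minor of their matrix of coefficients is then a non-zero algebraic number, and the relation forces it to vanish modulo $p$. There are finitely many $\zeta$, so this excludes only finitely many further primes. For all other primes we get \eqref{goal}.

\subsection{The case of triangle groups}\label{triangle}

Let $\Gamma$ be a triangle group and let $p$ satisfy the bound of Theorem \ref{main}. By \S\ref{good}, $p$ is good. We show that $\tilde\Gamma$ is conjugate to a subgroup of $\Gamma$.

Let $Y\to X$ be the Galois closure of $X$ over the $J$-line. Its group $H$ has order prime to $p$. Pull back $V_j$ and $\M$ to $Y$, and let $\alpha\in H$. Since $\alpha$ preserves the Schwarzian equation, $\alpha^*V\cong V\otimes P$ for a flat line bundle $P$ of order at most two. The submodule $V_j^-$ is determined by the $p$-curvature of $V_j$, and $\varphi^*P\cong P$. By \eqref{descent} and the full faithfulness of $\varphi^*$, we get $\alpha^*V_j\cong V_j\otimes P$ for all $j$. By \eqref{limit}, $\alpha^*\M\cong\M\otimes P$ modulo every power of $p$.

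Twisting by $P$ does not change the lift of Lemma \ref{canonical}. So $H$ acts on the canonical lift $\tilde Y$, and $\tilde X$ is an intermediate quotient. The curve $\tilde Y/H$ has genus zero and three branch points, with the same ramification as in the special fibre. Thus we may take $\tilde\Gamma$ of finite index in $\Gamma$, with $\tilde h=eh$. The two groups have the same commensurator, and Proposition \ref{lift} gives \eqref{goal} with no further exceptions. \qed

\subsection{Proof of Corollary \ref{criterion}}

We return to the variable $q$ of the Introduction. If $\Gamma$ is non-arithmetic, Theorem \ref{main} excludes the equation. If $\Gamma$ is arithmetic, it is commensurable with ${\rm PSL}(2,\Z)$ after an affine change of $\tau$. So $J$ is an algebraic function of $j$, whose Fourier variable is $cq^a$ for some positive rational $a$. A hyperbolic curve has at most one structure over $\Qb$, so $c$ and this algebraic relation are defined over $\Qb$. By Eisenstein's theorem on algebraic power series, $J$ is $p$-integral for almost all $p$. The classical modular equation of level two gives a relation between $J(q)$ and $J(\lambda q^2)$, where $\lambda^a=c$. We reduce it modulo $p$.

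\subsection{Proof of Corollary \ref{nohecke}}

A form of weight $2l$ with $p$-integral coefficients is $g\cdot(q\,dJ/dq)^l$, where $g$ is a modular function with $p$-integral coefficients. By Lemma \ref{hasse}, its reduction is algebraic over $k(\bar J)$. As $\bar f$ is not constant, $\bar J$ is also algebraic over $k(\bar f)$. If the series in 1 is the reduction of a form $f_1$, then
$$
c\,\bar f(q^{\ell^2})=\bar f_1(q^\ell)-\frac1\ell\sum_{\zeta^\ell=1}\bar f(\zeta q).
$$
So $\bar J(q^{\ell^2})$ is algebraic over the field generated by $\bar J(q^\ell)$ and the $\bar J(\zeta q)$. This contradicts Theorem \ref{main}. If 2 fails for the class of $a$ modulo $m$, then $\sum_{\zeta^m=1}\zeta^{-a}\bar f(\zeta q)\in k(q)$. The elements $\zeta^N$ are distinct, and this again contradicts Theorem \ref{main}.

\subsection{Proof of Corollary \ref{heckegroup}}

The group is non-arithmetic, and $J$ is $p$-integral for these primes by \cite{MS}. The covolume of $\Gamma$ is less than $\pi$, so its index in the commensurator is at most two. The three vertices have distinct orders, so $\Gamma$ is its own normalizer and the index is one. Hence $N=1$, and we apply Theorem \ref{main}.

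\subsection{Final remarks}

Integrality at $p$ produces the group $G$, which has the local properties of the $p$-divisible group of a universal elliptic curve. What separates the arithmetic groups is a correspondence, with $q\mapsto\lambda q^n$ as a branch, in the same characteristic $p$. If $J$ is integral at a second prime $\ell$, we obtain a similar group in characteristic $\ell$, but we have no way of comparing the two. This is the obstacle to proving that integrality at almost all primes is enough.

The theorems of Drinfeld and Abe, in the form given in \cite{KP}, realize rank two $F$-isocrystals such as $\M[1/p]$ inside abelian schemes in characteristic $p$. It would be interesting to know whether, for a group defined over $\Qb$, these always come from a modular embedding in characteristic zero. Finally, the inequality $p\geq\chi+2$ was used only in Lemma \ref{hasse}, and we do not know whether it can be removed.

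\end{document}
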